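\documentclass[letterpaper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\bbF}{\mathbb F}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cO}{\mathcal O}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title{The Limits of Algebraic Constructions for Even Cycles\\ and their Hypergraph Suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphs with $n$ vertices, $\Omega(n^{1+1/k})$ edges and girth greater than $2k$ are known for $k=2,3,5$. In each case one system of polynomial equations produces them over every finite field. We prove that no such system exists for any other $k\ge2$: the exponent is then at most $1+1/(k+1)$. For even $k$ it is enough to forbid $C_{2k}$. In particular, the best exponent that such a construction can reach is exactly $6/5$ for $C_8$, and exactly $11/5$ for the $3$-uniform suspension of $C_8$. In the other direction, we construct graphs with $\Omega(n^{7/6})$ edges and at most two paths of length six between any two vertices. This determines the order of the Tur\'an number of the theta graph $\theta_{6,3}$ and of all its suspensions.
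\end{abstract}
\begin{center}{\small\textbf{Keywords:} Even cycles, girth conjecture, algebraic constructions, hypergraph suspension, theta graphs.}\end{center}

\section{Introduction}

For an $r$-uniform hypergraph (an $r$-graph) $H$, let $\ex_r(n,H)$ be the maximum number of edges in an $n$-vertex $r$-graph with no copy of $H$, and write $\ex=\ex_2$. Bondy and Simonovits \cite{BS} showed that $\ex(n,C_{2k})=O(n^{1+1/k})$. The girth conjecture of Erd\H os \cite{Erdos} predicts that this order is attained for every $k$, even by graphs of girth greater than $2k$. Matching constructions are known only for $k\in\{2,3,5\}$ \cite{Benson,Wenger}. In the first open case, $\ex(n,C_8)$ lies between $\Omega(n^{6/5})$ and $O(n^{5/4})$.

The standard constructions share a form: one fixes a system of polynomial equations and solves it over larger and larger finite fields. This describes Benson's graphs \cite{Benson}, Wenger's graphs \cite{Wenger}, the arc construction on a normal rational curve \cite{MM}, and the graphs $\D(k,q)$ used by Lazebnik, Ustimenko and Woldar \cite{LUW}. It also describes the $3$-graphs $\D_3(k,q)$ with which Mukherjee \cite{Muk} began the study of suspensions of long even cycles. Our main purpose is to show that this method cannot prove any new case of the girth conjecture. We state the results first for graphs and then for hypergraphs.

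\subsection{Graphs}

\begin{defn}[Algebraic graphs]
Let $K$ be an algebraically closed field. An \emph{algebraic graph} over $K$ is an infinite bipartite graph $G$ whose parts $A\subseteq K^a$, $B\subseteq K^b$ and edge set $E\subseteq A\times B$ are finite unions of sets defined by polynomial equations and inequations. Its \emph{exponent} is
\[
\rho(G)=\frac{\dim E}{\max\{\dim A,\dim B\}}.
\]
\end{defn}

The link with finite graphs is as follows. Suppose that the polynomials have coefficients in $\bbF_{q_0}$ and $q$ runs over the powers of $q_0$, or that they have integer coefficients and $q$ runs over the primes. Take $K=\overline{\bbF}_{q_0}$ or $K=\overline{\mathbb Q}$ accordingly, and let $G(\bbF_q)$ be the graph defined by the same polynomials over $\bbF_q$.

If $G(\bbF_q)$ is $C_\ell$-free for all large $q$, then so is $G$. Indeed, a cycle over $\overline{\bbF}_{q_0}$ lies in arbitrarily large finite subfields, and a cycle over a number field survives reduction modulo every large prime that splits completely. Also, by the Lang--Weil estimate \cite{LW}, for infinitely many $q$ the $n$-vertex graph $G(\bbF_q)$ has $\Theta(n^{\rho(G)})$ edges. Thus $\rho(G)$ is the exponent that the construction delivers.

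Our main result puts no restriction on the characteristic, the number of variables or the degrees of the polynomials, and assumes no symmetry.

\begin{thm}\label{thm:main}
Let $k\ge4$ and $k\ne5$, and let $G$ be an algebraic graph with no $C_{2k}$. If $k$ is odd, suppose also that $G$ has no $C_{2k-2}$. Then
\[
\rho(G)\le 1+\frac1{k+1}.
\]
\end{thm}

The graph $\D(5,q)$ has $2q^5$ vertices, $q^6$ edges and no $C_8$ \cite{LUW}. Together with the classical examples for $k=2,3,5$, this gives the following.

\begin{cor}\label{cor:girth}
For $k\ge2$, an algebraic graph with girth greater than $2k$ and exponent $1+1/k$ exists if and only if $k\in\{2,3,5\}$. The largest exponent of a $C_8$-free algebraic graph is exactly $6/5$.
\end{cor}

\begin{rmk}
Shaska and Ustimenko \cite{SU} proved the analogue of the bound $1+1/k$ for homogeneous algebraic graphs of large girth. The list $2,3,5$ is familiar from the theorem of Feit and Higman \cite{FH} on finite generalized polygons, and from the classification of algebraic polygons by Kramer and Tent \cite{KT}. Those results concern graphs whose girth is exactly twice their diameter, whereas we assume nothing about the diameter. Our last step, a linear relation between valuations of the turns of a cycle, is modelled on Van Maldeghem's polygons with valuation \cite{VM}. For obstructions to algebraic constructions of $K_{s,t}$-free graphs, see \cite{BBK}.

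Theorem~\ref{thm:main} is not an upper bound on $\ex(n,C_{2k})$, and the girth conjecture remains open. The theorem also leaves out constructions whose equations change with the field, or which work only over selected fields, such as the graphs $G(2^r,s)$ of \cite{Muk}.
\end{rmk}

Our second result is a construction of this field-dependent kind. Let $\theta_{k,t}$ consist of $t$ internally disjoint paths of length $k$ with the same ends, so that $\theta_{k,2}=C_{2k}$. Faudree and Simonovits \cite{FS} proved that $\ex(n,\theta_{k,t})=O(n^{1+1/k})$, and Conlon \cite{Conlon} showed that this is tight when $t$ is large in terms of $k$. For $t=3$ and $k\notin\{2,3,5\}$, the only tight case we know of is $k=4$, due to Verstra\"ete and Williford \cite{VW}. We settle the next case.

\begin{thm}\label{thm:theta}
For every power $q$ of $3$, there is a $q$-regular bipartite graph on $2q^3(q^3-1)$ vertices in which any two vertices are joined by at most two paths of length $6$. Consequently, $\ex(n,\theta_{6,3})=\Theta(n^{7/6})$.
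\end{thm}

\subsection{Hypergraphs}

The $r$-uniform \emph{suspension} $\widetilde H$ of a graph $H$ is obtained by adding the same $r-2$ new vertices to every edge. Thus an $r$-graph is $\widetilde H$-free exactly when the link of every $(r-2)$-set is $H$-free. Mukherjee \cite{Muk} proved that $\ex_3(n,\widetilde C_6)=\Theta(n^{7/3})$ and $\ex_3(n,\widetilde C_8)=\Omega(n^{11/5})$. Liu \cite{Liu} has since found the order of $\ex_r(n,\widetilde C_6)$ and $\ex_r(n,\widetilde C_{10})$ for all $r$.

Define algebraic $r$-partite $r$-graphs and their exponents as for graphs. Their links are algebraic graphs. Applying Theorem~\ref{thm:main} to each link and adding the dimensions of $r-2$ parts, we obtain the next statement.

\begin{cor}
For even $k\ge4$, an algebraic $r$-partite $r$-graph with no $\widetilde C_{2k}$ has exponent at most $r-1+1/(k+1)$. In particular, the exponent $11/5$ of Mukherjee's $\widetilde C_8$-free $3$-graphs $\D_3(5,q)$ is the largest possible for an algebraic $3$-graph.
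\end{cor}

The graphs of Theorem~\ref{thm:theta} have enough symmetry to be lifted to every uniformity.

\begin{thm}\label{thm:susp}
For every fixed $r\ge3$, we have $\ex_r(n,\widetilde\theta_{6,3})=\Theta(n^{r-1+1/6})$.
\end{thm}

Section~2 contains the proof of Theorem~\ref{thm:main}. Section~3, which can be read independently, contains the proofs of Theorems~\ref{thm:theta} and~\ref{thm:susp}.

\section{Upper bounds on $\rho(G)$}

We treat all characteristics together. When $K$ has characteristic $p>0$, we replace each variety by its perfection, that is, we adjoin all $p$-power roots of its regular functions. This does not change the Zariski topology or the points over perfect rings, and it turns purely inseparable covers into isomorphisms. Hence, in every characteristic, a dominant map between irreducible varieties of equal dimension is \'etale on a dense open set.

By the topological invariance of \'etale maps, a variety \'etale over the perfection of a smooth variety $X$ is the perfection of a variety \'etale over $X$. We take local rings and divisors on this smooth model, where a $p$-power of each of our functions is regular.

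\subsection{Walks and rich cycles}

We begin by putting the graph in a convenient form.

\begin{lemma}\label{lem:normal}
Let $G$ be an algebraic graph with $\rho(G)>1$. There are integers $d,e\ge1$ with $1+e/d\ge\rho(G)$, and a bipartite graph $\Gamma$ with the following properties.
\begin{enumerate}
\item Its parts $V_0,V_1$ are smooth irreducible varieties of dimension $d$, and its edge set $E\subseteq V_0\times V_1$ is locally closed and irreducible of dimension $d+e$.
\item There is a graph homomorphism $\varphi:\Gamma\to G$, given on each part by a morphism with finite fibres.
\item Each projection $E\to V_i$ is surjective with geometrically irreducible fibres, and there is a morphism $x_i:E\to\mathbb A^e$ such that the induced map $E\to V_i\times\mathbb A^e$ is \'etale.
\end{enumerate}
\end{lemma}

\begin{proof}
For an irreducible locally closed set $E$ of edges, let $A',B'$ be the closures of its projections. Choose $E$ of least positive dimension subject to $\dim E\ge\rho(G)\max\{\dim A',\dim B'\}$. Both projections have positive dimension. If $\dim A'>\dim B'$, then the preimage of a general hypersurface of $A'$ has a component of dimension $\dim E-1$ whose projections have dimension at most $\dim A'-1$. This contradicts minimality. By symmetry $\dim A'=\dim B'=:d$, and we put $e=\dim E-d$.

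Let the function fields of $V_0$ and $V_1$ be the algebraic closures of $K(A')$ and $K(B')$ in $K(E)$. The generic fibres of the rational maps $E\to V_i$ are then geometrically irreducible. Let $x_i$ be a transcendence basis of $K(E)$ over $K(V_i)$. All the assertions hold once we shrink $E$ to a suitable dense open subset and replace each $V_i$ by the image of $E$.
\end{proof}

Fix $\Gamma$ for the rest of this section. Let $T$ be a finite tree whose colour classes are assigned to $V_0$ and $V_1$, and let $\Hom(T)$ be the variety of homomorphisms $T\to\Gamma$. Adding a leaf to $T$ is a base change of $E\to V_i$. Hence $\Hom(T)$ is smooth and irreducible of dimension $d+e|E(T)|$.

For a path we obtain the variety $W_m$ of walks $w=(w_0,\dots,w_m)$ that start in a prescribed part. Put $\pi(w)=(w_0,w_m)$, and let $H_m$ be the closure of $\pi(W_m)$. For $u\in V_i$ and a neighbour $y$, write $x(u,y)$ for the value of $x_i$ on the edge $uy$. For $1\le i<m$, let
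\[
a_i(w)=x(w_i,w_{i+1})-x(w_i,w_{i-1}),\qquad D_i=\{w\in W_m:w_{i-1}=w_{i+1}\}.
\]
The map $(w_0,x(w_0,w_1),a_1,\dots,a_{m-1})$ is \'etale. Since the diagonal of an \'etale map is open, equality of two neighbours of a vertex is locally expressed by $e$ equations. In particular, $D_i$ is defined by $a_i=0$ near each of its points. Also, $D_i$ is irreducible, being of the form $\Hom(T)$.

A walk is \emph{reduced} if it lies in no $D_i$. A closed walk is \emph{trivial} if repeatedly deleting backtracking steps shrinks it to a vertex. Two different reduced walks with the same ends form a nontrivial closed walk.

We allow vertices with coordinates in an algebraically closed field $\Omega$ of infinite transcendence degree over $K$. By the Nullstellensatz, this creates no new cycle lengths in $G$. For finite tuples $b,c$, let $\dim c$ be the transcendence degree of $K(c)$ over $K$, and let $\dim(c/b)=\dim(b,c)-\dim b$. We say that $c$ \emph{specializes} to $\bar c$ if $\bar c$ satisfies every polynomial equation over $K$ that $c$ does. In that case $\dim\bar c\le\dim c$, with equality only if the two tuples satisfy the same equations.

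Let $L$ be the algebraic closure of $K(b)$. A \emph{fresh copy} of $c$ over $b$ is a tuple $\tilde c$ that satisfies exactly the same equations over $L$ as $c$, and is algebraically independent over $L$ from all tuples chosen earlier. Then $(c,\tilde c)$ specializes to $(c,c)$. If a vertex of $c$ is not algebraic over $b$, then its copy is not algebraic over the earlier vertices, so its image under $\varphi$ is new.

\begin{defn}[Small tuples and rich walks]
Let $u_0u_1$ be a generic edge of $\Gamma$, with $u_i\in V_i$. A tuple of vertices is \emph{small} if it specializes to the tuple obtained by replacing each entry in $V_i$ with $u_i$. A closed walk $c$ of length $2m$ is \emph{rich} if it is small and nontrivial, and
\[
\dim c>d+(m-1)e.
\]
\end{defn}

Subtuples of small tuples are small, and so is any tuple that specializes to a small one. The generic point of $\Hom(T)$ is small. Every vertex of a small tuple has dimension $d$. If two of its vertices $u\ne u'$ lie in $V_i$, then $(u,u')$ specializes properly to $(u_i,u_i)$, so $\dim(u,u')>d$. Therefore
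\begin{equation}\label{eq:inj}
\varphi\text{ is injective on the vertices of a small tuple.}
\end{equation}

Theorem~\ref{thm:main} follows from three propositions.

\begin{prop}\label{prop:rich}
If $k$ is even and $G$ is $C_{2k}$-free, then $\Gamma$ has no rich cycle of length at most $2k$.
\end{prop}

\begin{prop}\label{prop:curves}
Let $k\ge3$. If $\Gamma$ has no rich cycle of length at most $2k$ and $d<(k+1)e$, then $e=1$ and $d=k$.
\end{prop}

\begin{prop}\label{prop:cosine}
Let $k\ge2$. Suppose that $G$ is $C_{2k}$-free, that $\Gamma$ has no rich cycle of length at most $2k$, and that $e=1$ and $d=k$. Then $k\in\{2,3,5\}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\rho(G)>1+1/(k+1)$, then Lemma~\ref{lem:normal} gives $d<(k+1)e$. There is no rich cycle of length at most $2k$. For even $k$ this is Proposition~\ref{prop:rich}. For odd $k$, apply that proposition to $k-1$, and exclude length $2k$ by \eqref{eq:inj}. Propositions~\ref{prop:curves} and~\ref{prop:cosine} now give $k\in\{2,3,5\}$, a contradiction.
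\end{proof}

All three proofs use the following estimate. For a walk $w$, put
\[
f(w)=\dim(w/\pi(w)),\qquad \sigma(w)=\dim w+f(w)=\dim\pi(w)+2f(w).
\]
The \emph{double} of $w$ is the closed walk formed by $w$ and a fresh copy of $w$ over its ends. It has dimension $\sigma(w)$. It is small if $w$ is small, and it is nontrivial if $w$ is reduced and $f(w)>0$.

\begin{lemma}\label{lem:double}
\hfill
\begin{enumerate}
\item A rich closed walk is either a cycle or contains a shorter rich cycle.
\item Suppose that there is no rich cycle of length at most $2j$. If $w$ is a small reduced walk of length $j$ with $f(w)>0$, then $\sigma(w)\le d+(j-1)e$. In particular, a generic walk of length $j$ is algebraic over its ends, and $\dim H_j=d+je$.
\end{enumerate}
\end{lemma}

\begin{proof}
A trivial closed walk of length $2j$ is the image of a tree with at most $j$ edges, so its dimension is at most $d+je$. A rich closed walk $c$ that is not a cycle splits at a repeated vertex into two shorter small closed walks $c',c''$, at least one of them nontrivial. The common vertex has dimension $d$, so $\dim c\le\dim c'+\dim c''-d$. It follows that $c'$ or $c''$ is rich, and induction gives part 1. For part 2, apply part 1 to the double of $w$.
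\end{proof}

\subsection{Proof of Proposition~\ref{prop:rich}}

Let $2m\le2k$ be the least length of a rich cycle. By \eqref{eq:inj}, $m<k$. We shall lengthen a cycle step by step until it has length exactly $2k$.

Call a path \emph{flexible} if none of its internal vertices is algebraic over its ends. A \emph{long rung} is a flexible path of length $m+1$ in a rich $2m$-cycle. A \emph{short rung} is a flexible path of length $m$ whose double is a rich cycle.

\begin{clm}\label{clm:rung}
Let $c=(c_i)_{i\in\mathbb Z/2m}$ be a rich cycle. For each $i$, either $c_i\cdots c_{i+m+1}$ is a long rung, or one of the pairs $(c_i,c_{i+m})$ and $(c_{i+1},c_{i+m+1})$ is joined by a short rung. If $m=2$, then the first alternative holds.
\end{clm}

\begin{proof}
Take $i=0$. If $m=2$, then $c_3c_0$ is an edge, while $(c_3,c_0,c_1)$ and $(c_2,c_3,c_0)$ specialize properly to a generic edge. So neither $c_1$ nor $c_2$ is algebraic over $(c_0,c_3)$, as required.

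In general, suppose that an internal vertex $z$ of $c_0\cdots c_{m+1}$ is algebraic over $(c_0,c_{m+1})$. It divides this path into paths $w',w''$. Let $w$ be the rest of the cycle, which has length $m-1$. Then
\[
\dim c\le\dim\pi(w)+f(w)+f(w')+f(w''),\qquad
\dim\pi(w)\le\dim\pi(w')+\dim\pi(w'')-d.
\]
Hence $2\dim c\le\sigma(w)+\sigma(w')+\sigma(w'')-d$. Lemma~\ref{lem:double} gives $\sigma(w)\le d+(m-1)e$, whether or not $f(w)=0$. If $f(w')$ and $f(w'')$ are both positive, then both paths have length between $2$ and $m-1$, and the lemma gives $\sigma(w')+\sigma(w'')\le2d+(m-1)e$. This contradicts the richness of $c$.

By symmetry we may therefore assume that $f(w')=0$, where $w'$ joins $c_0$ to $z$. Then $c_1$ is algebraic over $\pi(w)$, so
\[
\dim(c_1,c_{m+1})\le\dim w\le d+(m-1)e.
\]
The two halves $v,v'$ of $c$ between $c_1$ and $c_{m+1}$ satisfy $\sigma(v)+\sigma(v')\ge2\dim c$. One of them, say $v$, has $\sigma(v)>d+(m-1)e$, and hence $f(v)>0$. Its double is rich, and is a cycle by Lemma~\ref{lem:double} and the choice of $m$. An internal vertex algebraic over the ends would be repeated in the double. So $v$ is a short rung.
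\end{proof}

Let a rung of length $\ell$ have ends $y,z$. Call an integer $t\ge0$ \emph{available} for it if there is a flexible path of length $\ell+2t$ from $y$ to $z$ on which $\varphi$ is injective.

\begin{clm}\label{clm:gaps}
For every rung, $0$ is available, and so is at least one of any two consecutive nonnegative integers.
\end{clm}

\begin{proof}
Start from the rung itself. We repeatedly replace a rung in the current path by a path with the same ends that again contains a rung. At each step we first take a fresh copy of the cycle $c$ below over the ends of the old rung, and then a fresh copy of the new rung over its own ends. The vertices of $c$ that we insert are not algebraic over the old ends. Together with \eqref{eq:inj}, this keeps the path flexible and keeps $\varphi$ injective on it.
\begin{itemize}
\item \textbf{Case 1:} the rung is long, say $c_0\cdots c_{m+1}$ in a rich cycle $c$. Apply Claim~\ref{clm:rung} with $i=m$. If it gives a long rung between $c_1$ and $c_m$, use that rung with the edges $c_0c_1$ and $c_mc_{m+1}$. The length grows by $2$. Otherwise, use a short rung joining $(c_0,c_m)$ or $(c_1,c_{m+1})$, together with one of these edges. The length is unchanged, and the new rung is short.
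\item \textbf{Case 2:} the rung is short. Let $c$ be its double, with $c_0,c_m$ the ends of the rung. Apply Claim~\ref{clm:rung} with $i=1$. For $m\ge3$, we obtain a short rung joining $(c_1,c_{m+1})$ or $(c_2,c_{m+2})$, or a long rung joining $(c_1,c_{m+2})$. Connect it to $c_0$ and $c_m$ along $c_0c_1c_2$ and $c_mc_{m+1}c_{m+2}$. The length grows by $2$ or $4$. For $m=2$, replace the edge $c_0c_1$ of $c_0c_1c_2$ by a long rung, so that the length grows by $2$.
\end{itemize}
The length is unbounded and grows by $0$, $2$ or $4$ at each step.
\end{proof}

If $m$ is even and there are no short rungs, then only the first alternative of Case 1 occurs, and every $t$ is available for a long rung. Two paths between its ends, the second one fresh, then give a $C_{2k}$ in $G$.

In the remaining cases we find a cycle of length $2m_0$ through two edge-disjoint rungs, where $m_0\in\{m,m+1\}$ is even. If $m$ is even, take the double of a short rung. If $m$ is odd and there is a long rung, take its double. Finally, suppose that $m$ is odd and there is no long rung. By Claim~\ref{clm:rung}, one of any two consecutive antipodal pairs of a rich cycle is joined by a short rung. Since the number of these pairs is odd, two consecutive ones are, say $(c_0,c_m)$ and $(c_1,c_{m+1})$. Take fresh copies of the two rungs and the edges $c_0c_1$ and $c_mc_{m+1}$.

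Let $I,J$ be the sets of available integers for the two rungs, and let $s=k-m_0$, an even nonnegative integer. By Claim~\ref{clm:gaps}, both $I$ and $s-J$ meet every pair of consecutive integers in $[0,s]$. If they were disjoint there, they would alternate, which is impossible because $0\in I$ and $s\in s-J$. Hence $s=t+t'$ with $t\in I$ and $t'\in J$. Replace the rungs by fresh copies of the corresponding paths. The image under $\varphi$ is a $C_{2k}$ in $G$, a contradiction. \hfill$\Box$

\subsection{Proof of Proposition~\ref{prop:curves}}

By Lemma~\ref{lem:double}, $d+ke=\dim H_k\le2d$, so $d\ge ke$. It therefore suffices to show that $e=1$.

We use three facts about local cohomology \cite[Chapters 3 and 6]{BrSh}. Let $R$ be a Noetherian local ring. For a nonempty closed set $Y\subseteq\operatorname{Spec}R$, let $\cd(Y)$ be the largest $j$ with $\mathrm H^j_Y(R)\ne0$. First, $\cd(Y)\le r$ if $Y$ is the zero set of $r$ elements. Second, the closed point has $\cd$ equal to $\dim R$. Third, the Mayer--Vietoris sequence gives
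\begin{align}
\cd(Y\cup Y')&\le\max\{\cd(Y),\ \cd(Y'),\ \cd(Y\cap Y')-1\},\label{eq:union}\\
\cd(Y\cap Y')&\le\max\{\cd(Y),\ \cd(Y'),\ \cd(Y\cup Y')+1\}.\label{eq:meet}
\end{align}
We apply them as in the usual proofs of connectedness theorems \cite[Chapter 19]{BrSh}.

Let $\bar w$ be a generic point of $D_1\cap D_2\cap D_3\cap D_4\subseteq W_{k+2}$. This walk crosses its first edge five times, and $\bar w_4\cdots\bar w_{k+2}$ is a generic walk of length $k-2$. Let $R$ be the local ring of $W_{k+2}$ at $\bar w$, so that $\dim R=4e$. Let $Z$ be the closed subset of $\operatorname{Spec}R$ defined by $\pi^{-1}(H_{k-2})$. The point $\pi(\bar w)$ is generic in $H_{k-2}$, which has codimension $d-(k-2)e\le3e-1$. Pulling back a system of parameters at that point shows that $Z$ is the zero set of at most $3e-1$ elements. In particular, $\cd(Z)\le3e-1$.

\begin{clm}\label{clm:five}
The set $Z$ is the union of the five sets
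\begin{gather*}
S=\{w_0=w_2=w_4\},\qquad S'=\{w_1=w_3=w_5\},\\
T_1=\{w_0=w_2,\ w_3=w_5\},\quad T_2=\{w_1=w_3,\ w_0=w_4\},\quad T_3=\{w_2=w_4,\ w_1=w_5\}.
\end{gather*}
\end{clm}

\begin{proof}
These are precisely the ways to delete two backtracking steps within $w_0\cdots w_5$, so each set lies in $Z$.

Conversely, consider a component of $\pi^{-1}(H_{k-2})$ through $\bar w$. It dominates $H_{k-2}$, and has codimension less than $3e$ by Krull's theorem. Let $L$ be the algebraic closure of $K(\pi(\bar w))$. By Lemma~\ref{lem:double}, $\bar w$ is defined over $L$. Choose an irreducible component through $\bar w$ of the fibre over $\pi(\bar w)$, and let $w$ be its generic point over $L$. Then $w$ is generic in the original component, and $(w,\bar w)$ specializes to $(\bar w,\bar w)$.

Thus $w$ and $\bar w_4\cdots\bar w_{k+2}$ form a small closed walk of length $2k$ and dimension greater than $d+(k-1)e$. It cannot be rich, so it is trivial. Hence $w$ reduces to $\bar w_4\cdots\bar w_{k+2}$ by two deletions. Any equality $w_i=w_j$ also holds in $\bar w$, and the vertices $\bar w_4,\dots,\bar w_{k+2}$ are distinct by Lemma~\ref{lem:double}. So both deletions take place within $w_0\cdots w_5$.
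\end{proof}

Each of the five sets is obtained by twice equating two neighbours of a vertex, so it is the zero set of $2e$ elements. In the same way, $T_i\cap S$ and $Q_i:=T_i\cap S'$ are zero sets of $3e$ elements. Moreover, $S\cap S'$ and all the intersections $T_i\cap T_j$ with $i\ne j$ consist of the closed point.

Put $Y=S\cup T_1\cup T_2\cup T_3$. Three applications of \eqref{eq:union} give $\cd(Y)\le3e-1$. We have $Y\cup S'=Z$ and $Y\cap S'=Q_1\cup Q_2\cup Q_3$, so \eqref{eq:meet} gives
\[
\cd(Q_1\cup Q_2\cup Q_3)\le3e.
\]
By \eqref{eq:union}, $\cd(Q_1\cup Q_2)\le4e-1$. Finally, $(Q_1\cup Q_2)\cap Q_3$ is the closed point, and \eqref{eq:meet} yields
\[
4e\le\max\{4e-1,\ 3e,\ 3e+1\}.
\]
Therefore $e=1$. \hfill$\Box$

\subsection{Proof of Proposition~\ref{prop:cosine}}

Now $e=1$ and $d=k$. By Lemma~\ref{lem:double}, $\pi$ is dominant and generically finite on $W_k$, while $H_{k-1}$ is a hypersurface in a smooth variety of dimension $2k$. The plan is to show that the equation of this hypersurface becomes a monomial on $W_{k+1}$, and then to find a recurrence for its exponents.

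\begin{clm}\label{clm:monomial}
Every component of $\pi^{-1}(H_{k-1})\subseteq W_{k+1}$ whose generic point is small is one of $D_1,\dots,D_k$.
\end{clm}

\begin{proof}
Let $w$ be the generic point, so that $\dim w\ge2k$. It is enough to rule out that $w$ is reduced, so suppose it is. Every subwalk of length $j\le k$ has dimension at least $d+j-1$, and is therefore algebraic over its ends by Lemma~\ref{lem:double}. In particular its ends are distinct, and $w$ is algebraic over $(w_0,w_i,w_{k+1})$ for each $1\le i\le k$.

Taking $i=1$ gives $\dim\pi(w)\ge2k-1$. So $\pi(w)$ is generic in $H_{k-1}$, and $w_0,w_{k+1}$ are the ends of a generic walk $w'$ of length $k-1$. This walk is algebraic over $\pi(w)$. No internal vertex of $w$ is algebraic over $\pi(w)$, because $\dim w>\dim\pi(w)$. By \eqref{eq:inj}, the images of $w$ and $w'$ form a $C_{2k}$ in $G$, a contradiction.
\end{proof}

Let $W'\subseteq W_{k+1}$ be the complement of the other components. For any tree $T$ and any walk of length $k+1$ in $T$, a general point of $\Hom(T)$ maps this walk into $W'$, since the generic point is small.

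Let $\cO$ be the integral closure of $K[[\varepsilon]]$ in an algebraic closure of its fraction field. It is a perfect henselian valuation ring with residue field $K$, and its valuation $\nu$ takes values in $\mathbb Q\cup\{\infty\}$. For a walk $w$ over $\cO$ with reduction $\bar w$, define the \emph{depth} at $w_i$ by
\[
t_i=\begin{cases}\nu(a_i(w))&\text{if }\bar w_{i-1}=\bar w_{i+1},\\0&\text{otherwise.}\end{cases}
\]
The depth depends only on $w_{i-1},w_i,w_{i+1}$ and is unchanged by reversing the walk. It is positive in the first case.

Consider walks starting in $V_\alpha$, and let $h$ be a local equation of $H_{k-1}$ at $\pi(\bar w)$. On the smooth variety $W'$, the pullback of this hypersurface is a divisor $\sum_i\tau^\alpha_iD_i$. The coefficients are rational, and they are positive because $D_i\subseteq\pi^{-1}(H_{k-1})$. Hence
\begin{equation}\label{eq:mono}
\nu\bigl(h(w_0,w_{k+1})\bigr)=\sum_{i=1}^k\tau^\alpha_it_i\qquad\text{whenever }\bar w\in W'.
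\end{equation}

The left side depends only on the ends of $w$. Let $c$ be a closed walk of length $2k+2$ over $\cO$, all of whose halves reduce into $W'$. If $c_j\in V_\alpha$, then comparing the two halves that start at $c_j$ gives
\begin{equation}\label{eq:halves}
\sum_{i=1}^k\tau^\alpha_it_{j+i}=\sum_{i=1}^k\tau^\alpha_it_{j-i}.
\end{equation}

We apply this to two closed walks, built by Hensel's lemma from two facts. First, an edge over $K$ can be lifted to $\cO$ once we prescribe lifts of one end and of the coordinate $x$. Second, a general walk of length $k$ over $K$ can be lifted once we prescribe lifts of both ends, because $\pi$ is generically \'etale on $W_k$. Fix $\beta\in\{0,1\}$, read superscripts modulo $2$, and put $\tau_0^\alpha=\tau_{k+1}^\alpha=0$.

\medskip
\noindent\textbf{A doubled path.} Let $c_0\cdots c_{k+1}$ be a general walk over $K$ with $c_0\in V_\beta$. Lift $c_1$ to a neighbour $c_{-1}$ of $c_0$ with $x(c_0,c_{-1})=x(c_0,c_1)+\varepsilon$. Then lift $c_1\cdots c_{k+1}$ to a walk from $c_{-1}$ to $c_{k+1}$. In the resulting closed walk, $t_0=1$ and $t_{k+1}=:\lambda_\beta>0$, while all other depths vanish. For $1\le j\le k$, equation \eqref{eq:halves} reads
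\begin{equation}\label{eq:first}
\lambda_\beta\,\tau^{\beta+j}_{k+1-j}=\tau^{\beta+j}_j.
\end{equation}
In particular, $\lambda_\beta$ is finite and rational.

\medskip
\noindent\textbf{A doubled fork.} Take a general tree over $K$ consisting of a path $u_0\cdots u_{k-1}$, with $u_0\in V_\beta$, and two further neighbours $y,y'$ of $u_0$. Lift $(u_0,u_{k-1})$ to a pair $(c_0,c_{k+1})$ over $\cO$ that does not lie on $H_{k-1}$. Lift $y,y'$ to neighbours $c_1,c_{-1}$ of $c_0$. Finally, lift $yu_0\cdots u_{k-1}$ and $y'u_0\cdots u_{k-1}$ to walks from $c_1$ and $c_{-1}$ to $c_{k+1}$.

The only nonzero depths of this closed walk are $t_1$, $t_{-1}$ and $t_{k+1}$. By \eqref{eq:mono}, $t_1=t_{-1}<\infty$. With $\mu_\beta=t_{k+1}/t_1$, equation \eqref{eq:halves} reads
\begin{equation}\label{eq:second}
\mu_\beta\,\tau^{\beta+j}_{k+1-j}=\tau^{\beta+j}_{j-1}+\tau^{\beta+j}_{j+1}\qquad(1\le j\le k).
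\end{equation}
Thus $\mu_\beta$ is also a positive rational number.

\medskip
Put $\kappa_\beta=\mu_\beta/\lambda_\beta$ and $\tau_j=\tau^0_j$. Using \eqref{eq:first} and \eqref{eq:second} with $\beta\equiv j\pmod 2$, we find
\[
\tau_{j-1}+\tau_{j+1}=\kappa_{j\bmod2}\,\tau_j\qquad(1\le j\le k).
\]
So the vector with entries $\sqrt{\kappa_{j\bmod2}}\,\tau_j$ is a positive eigenvector of the path on $k$ vertices, with eigenvalue $\sqrt{\kappa_0\kappa_1}$. By the Perron--Frobenius theorem,
\[
\kappa_0\kappa_1=4\cos^2\frac{\pi}{k+1}.
\]
The left side is rational, and the right side is an algebraic integer in $(0,4)$. The common value is therefore $1$, $2$ or $3$, which means that $k$ is $2$, $3$ or $5$. \hfill$\Box$

\medskip
Proposition~\ref{prop:rich} fails for odd $k$, since Wenger's $C_{10}$-free graphs contain rich $8$-cycles. This is the source of the extra hypothesis in Theorem~\ref{thm:main}, and it leaves the following question.

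\begin{prob}
For odd $k\ge7$, does every $C_{2k}$-free algebraic graph have exponent at most $1+1/(k+1)$?
\end{prob}

\section{Lower bounds for $\theta_{6,3}$ and its suspensions}

Our graph is a congruence quotient of a tree, in the tradition of Morgenstern's Ramanujan graphs \cite{Morg}. We shall turn the paths between two given vertices into roots of a single quadratic equation.

Let $q$ be a power of $3$, and put $F=\bbF_q$ and $L=\bbF_{q^3}$. Choose $\alpha\in L\setminus F$ of trace zero, let $N\in F[s]$ be its minimal polynomial, and put $U=F+F\alpha$. In characteristic $3$ all elements of $U$ have trace zero. So each $\xi\in U\setminus F$ satisfies $\xi^3=a\xi+b$ for some $a\in F$ and $b\in F^*$, and therefore
\begin{equation}\label{eq:basis}
\xi,\quad \xi^3,\quad 1+\beta\xi^2\quad\text{form an $F$-basis of $L$ for every }\beta\in F^*.
\end{equation}
This is the only use of the characteristic.

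\begin{defn}[The bipartite graphs $\mathrm T(q)$]
Let $\mathcal G=\{g\in\GL_2(L):\det g\in F^*\}$ and $P_0=\GL_2(F)$. Let $P_1$ be the group of upper triangular matrices in $\GL_2(F[s])$ whose entries have degree at most one. Setting $s=\alpha$ embeds $P_0$ and $P_1$ in $\mathcal G$. The graph $\mathrm T(q)$ has parts $\mathcal G/P_0$ and $\mathcal G/P_1$, with $gP_0$ adjacent to $gP_1$ for every $g\in\mathcal G$.
\end{defn}

Both before and after setting $s=\alpha$, the intersection $P_0\cap P_1$ is the upper triangular subgroup $B$ of $\GL_2(F)$. So the degrees in the two parts are $q+1$ and $q$.

Nagao's theorem \cite[Section II.1.6]{Serre} states that $\GL_2(F[s])$ is the free product of $\GL_2(F)$ and the upper triangular subgroup of $\GL_2(F[s])$, amalgamated over $B$. Hence the same coset construction inside $\GL_2(F[s])$ gives a forest. Evaluation at $\alpha$ maps this forest to $\mathrm T(q)$ bijectively on neighbourhoods. In particular, different paths starting at $P_i$ lift to paths in the forest with different ends.

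\subsection{Proof of Theorem~\ref{thm:theta}}

\begin{prop}\label{prop:two}
Any two vertices of $\mathrm T(q)$ are joined by at most two paths of length $6$.
\end{prop}

\begin{proof}
By left translation, we may assume that the paths start at $P_i$, where $i\in\{0,1\}$. Write $X(\ell)=\left(\begin{smallmatrix}1&\ell\\0&1\end{smallmatrix}\right)$ and $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Since $P_0\setminus B=BJB$, the end of a lifted path is contained in a double coset $P_iM_0P_i$, where
\begin{align*}
M_0&=X(\beta\ell)JX(\ell)JX(\gamma\ell)=\begin{pmatrix}1+\beta\ell^2&(\beta+\gamma)\ell+\beta\gamma\ell^3\\ \ell&1+\gamma\ell^2\end{pmatrix}&&\text{if }i=0,\\
M_0&=JX(\ell_1)JX(\ell_2)J=\begin{pmatrix}\ell_2&1\\1+\ell_1\ell_2&\ell_1\end{pmatrix}&&\text{if }i=1.
\end{align*}
Here $\beta,\gamma\in F^*$, and $\ell,\ell_1,\ell_2\in F[s]$ have degree exactly one. Translating by $P_i$, we may assume that the paths end at $M_0(\alpha)P_i$ for one such $M_0$.

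The lift of any of these paths ends at $MP_i$ for a unique $M$ with $M(\alpha)=M_0(\alpha)$, and different paths give different matrices $M$. By the normal forms, the entries of $M$ have degree at most $3$ if $i=0$, and degrees at most $\left(\begin{smallmatrix}3&4\\2&3\end{smallmatrix}\right)$ if $i=1$. So $M=M_0+NC$, where $C=(c_{ab})$ lies in a four-dimensional space $\mathcal C$ over $F$. For $i=0$, this is the space of constant matrices. For $i=1$, it consists of the matrices with $c_{21}=0$, constant diagonal and $\deg c_{12}\le1$.

The determinants of $M$ and $M_0$ are constants that agree at $\alpha$, so they are equal. Writing $\Lambda(C)=\operatorname{tr}(\operatorname{adj}(M_0)C)\in F[s]$, we obtain
\begin{equation}\label{eq:quad}
\Lambda(C)+N\det C=0.
\end{equation}
We claim that the linear map $C\mapsto\Lambda(C)(\alpha)$ from $\mathcal C$ to $L$ is surjective, and that $\Lambda(C)=\det C=0$ only for $C=0$.
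\begin{itemize}
\item \textbf{Case 1:} $i=0$. Here
\[
\Lambda(C)=c_{11}(1+\gamma\ell^2)+c_{22}(1+\beta\ell^2)-c_{12}\ell-c_{21}\bigl((\beta+\gamma)\ell+\beta\gamma\ell^3\bigr).
\]
Surjectivity follows from \eqref{eq:basis} with $\xi=\ell(\alpha)$. If $\Lambda(C)=0$, then $c_{21}=c_{12}=0$ and $c_{22}=-c_{11}$, so $\det C=0$ forces $C=0$.
\item \textbf{Case 2:} $i=1$. Here $\Lambda(C)=c_{11}\ell_1+c_{22}\ell_2-c_{12}(1+\ell_1\ell_2)$. Put $\xi_j=\ell_j(\alpha)$. If $\xi_1,\xi_2$ are linearly independent, then the image contains $U$ and the element $1+\xi_1\xi_2\notin U$, so it is $L$. If $\xi_2=\beta\xi_1$, then the image contains $\xi_1$, $1+\beta\xi_1^2$ and $\xi_1+\beta\xi_1^3$, so it is $L$ by \eqref{eq:basis}. If $\Lambda(C)=0$, then comparing degrees gives $c_{12}=0$, and $c_{11}c_{22}=0$ forces $C=0$.
\end{itemize}

The kernel of the linear map is thus a line $FC_0$. It contains every solution of \eqref{eq:quad}, because $N(\alpha)=0$. For $C=zC_0$, the equation becomes
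\[
z\Lambda(C_0)+z^2N\det C_0=0.
\]
Its coefficients are not both zero, so it has at most two roots.
\end{proof}

It remains to extract a regular subgraph. Since $[L:F]$ is odd, $\mathcal G/F^*\cong\PGL_2(L)$. This group acts on the projective line $L\cup\{\infty\}$, and the stabilizer $Q$ of $\infty$ has order $q^3(q^3-1)$.

A nonidentity element of $P_0/F^*$ fixes no point of degree three over $F$. Hence this group, which has order $q^3-q$, acts regularly on $L\setminus F$. Similarly, $P_1/F^*$ consists of the maps $z\mapsto az+u$ with $a\in F^*$ and $u\in U$, and it acts regularly on $L\setminus U$. Equivalently, $Q$ acts regularly on each of the sets
\[
A_0=\{gP_0:g^{-1}\infty\in L\setminus F\},\qquad A_1=\{gP_1:g^{-1}\infty\in L\setminus U\}.
\]

All $q$ neighbours of a vertex of $A_1$ lie in $A_0$. Identifying both sets with $Q$, we see that they induce a graph $\mathrm T'(q)$ in which $y\in A_0$ is adjacent to $z\in A_1$ exactly when $y^{-1}z\in\Sigma$, for a fixed set $\Sigma\subseteq Q$ of size $q$. By Proposition~\ref{prop:two}, this is the required graph.

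Taking the largest power $q$ of $3$ with $2q^6\le n$ gives $\ex(n,\theta_{6,3})=\Omega(n^{7/6})$. The matching upper bound is in \cite{FS}. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:susp}}

Applying the bound of \cite{FS} to each link gives $\ex_r(n,\widetilde\theta_{6,3})=O(n^{r-1+1/6})$.

For the lower bound, take $r$ disjoint copies of $Q$, and let $(g_1,\dots,g_r)$ be an edge when $g_1g_2\cdots g_r\in\Sigma$. This $r$-graph has $r|Q|$ vertices and $q|Q|^{r-1}$ edges. A nonempty link arises by fixing all coordinates except $g_i$ and $g_j$, where $i<j$. It is defined by a condition $ag_ibg_jc\in\Sigma$ with $a,b,c\in Q$ fixed. The substitution $y=(ag_ib)^{-1}$, $z=g_jc$ identifies it with $\mathrm T'(q)$, which is $\theta_{6,3}$-free. Taking the largest power $q$ of $3$ with $rq^6\le n$ completes the proof. \hfill$\Box$

\end{document}
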